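# A counterexample to do Carmo's conjecture in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently high dimension we construct a complete, noncompact, strongly stable immersed hypersurface of Euclidean space with nonzero constant mean curvature and bounded second fundamental form.

## 1. Introduction

A two-sided hypersurface $M^n\to\mathbb R^{n+1}$ of constant mean curvature (CMC) is *strongly stable* if $\int_M(|\nabla\varphi|^2-|A|^2\varphi^2)\ge0$ for all $\varphi\in C_c^\infty(M)$. This implies both weak (volume-preserving) stability and finite index. Do Carmo [dC] asked whether a complete noncompact stable CMC hypersurface of Euclidean space must be minimal. The affirmative statement is known as do Carmo's conjecture.

All previous results are affirmative.

- **Low dimensions.** The conjecture holds for $n=2$ (da Silveira [dS]), $n=3,4$ (Cheng [C], Elbert–Nelli–Rosenberg [ENR]), $n=5$ (Chen–Hong–Li [CHL], Miranda [M]) and $n=6$ (Wang [W1]).
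- **All dimensions, with a growth hypothesis.** It holds under polynomial volume growth (Alencar–do Carmo [AdC]) and under zero volume entropy (Ilias–Nelli–Soret [INS]).
- **All dimensions, for proper embeddings.** This was proved in [INS] assuming bounded curvature, and by Niu [N] without that assumption.

We show that the conjecture is false.

**Theorem.** *There is $n_0$ such that for every $n\ge n_0$ there is a smooth, complete, connected, noncompact, two-sided immersed hypersurface $M^n\to\mathbb R^{n+1}$ without boundary, with constant mean curvature $H\neq0$ and bounded second fundamental form, such that*
$$\int_M\big(|\nabla\varphi|^2-|A|^2\varphi^2\big)\ge\int_M\varphi^2\qquad\text{for all }\varphi\in C_c^\infty(M).\tag{1}$$

Thus the strongly stable, weakly stable and finite-index versions of the conjecture all fail. The hypotheses of [INS] and [N] cannot be dropped, even when the curvature is bounded. We do not estimate $n_0$, and the dimensions $7\le n<n_0$ remain open.

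**Method.** Our stability argument resembles the one that Wang [W2] used to disprove horospherical rigidity in hyperbolic space. When an end spreads in enough directions, a power of a radial function is a supersolution of the Jacobi operator, and the ground-state identity then gives stability.

On the cylinder $\mathbb R^J\times S^k$, with $J$ proportional to $k$ and both large, this idea works with a wide margin on any fixed ball of $\mathbb R^J$. It fails on the whole cylinder. We therefore stop the cylinder at radius about $100$ and let it branch into exponentially many randomly placed cylinders of the same kind, its *children*. These branch in turn. We build an explicit supersolution on the resulting tree, and we obtain exact solutions one generation at a time by a forced mean curvature flow.

Tree-like stable CMC hypersurfaces in hyperbolic space were found, by a different method, by Gaia–Mazzeo–Miranda [GMM]. We also borrow regularized maxima, random coverings in the style of Erdős–Rogers [ER], and maximum-principle arguments in the style of Korevaar [K] and Ecker–Huisken [EH].

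## 2. Conventions and three calculations

Let $\alpha>0$ be small with $1/\alpha\in\mathbb N$, and let $k$ be a large multiple of $1/\alpha$. Put $J=\alpha k$ and $n=J+k$. Write points of $\mathbb R^{n+1}$ as $(z,y)\in\mathbb R^J\times\mathbb R^{k+1}$, and let $r=|z|$.

The letters $c,C$ denote positive *absolute* constants. We first fix $\alpha$ small in terms of absolute constants, and then take $k$ large. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$ with $\alpha$ fixed. They are uniform in everything else, in particular in the number of generations. Derivatives of ambient functions and vector fields are measured in operator norm, while $|A|$ is the Hilbert–Schmidt norm. Set
$$E(r)=e^{-10r^2/\alpha},\qquad E_*=E(110),\qquad \eta=k^{-3/4},\qquad\tau=k^{-4/5},$$
$$\sigma=400\eta/E_*,\qquad a_1=10/E_*,\qquad a_2=30a_1/E_* .$$

We use $A=d\nu$ and $H=\operatorname{tr}A$. The cylinder $|y|=1$ with its outward normal then has $H=k$. We consider the flow
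$$\partial_tX=s\nu,\qquad s=k-H,\tag{2}$$
and regard hypersurfaces with $H=k$ as stationary solutions. With $\Box=\partial_t-\Delta$, the standard evolution equations are
$$\Box X=k\nu,\qquad \Box\nu=|A|^2\nu,\qquad\Box s=|A|^2s.$$
For an ambient function $F$ it follows that
$$\Box F=k\,\nu\cdot DF-\operatorname{tr}_{\nu^\perp}D^2F=\tfrac k2|\nu+DF|^2-\tfrac k2(1+|DF|^2)-\operatorname{tr}_{\nu^\perp}D^2F.\tag{3}$$
This depends only on the point and on the unit vector $\nu$. Note that $|\nabla F|\le|\nu+DF|$. For $r\le110$,
$$-\operatorname{tr}_{\nu^\perp}D^2E=(20k+O(1))E.\tag{4}$$

### The capped cylinder

Fix a smooth convex function $\ell(r)$ with $\ell=0$ for $r\le102+\sqrt\alpha$ and $\ell'=1$ for $r\ge102+2\sqrt\alpha$. Both $\ell$ and $\ell\ell'$ lie between $(r-102-2\sqrt\alpha)_+$ and $(r-102-\sqrt\alpha)_+$. Define
$$f=\tfrac12(1-|y|^2-\ell^2),\qquad \xi=-Df=(\ell\ell' z/r,\;y),$$
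$$\Omega=\{r<110,\ |y|<2\}\cup\{90<r<110,\ |y|<10\}.$$
The set $\{f\ge-1\}$ is a compact subset of $\Omega$, and $1-2f-\alpha\le|\xi|^2\le1-2f$.

**Lemma 1.** *Let $\vartheta=aE(r)$, where $a$ is a constant with $\eta\le a=O(\eta)$, and let $g=f+\vartheta$. Then on $\Omega$, for every $\nu$,*
$$\Box g\ge\tfrac k2|\nu+Dg|^2+kg+18k\vartheta .$$

*Proof.* We have $|Dg|^2\le1-2f+2\ell\ell'|\vartheta'|+\vartheta'^2$. The eigenvalues of $-D^2f$ are $1$ ($k+1$ times), $\ell\ell'/r$ ($J-1$ times) and $(\ell\ell')'\ge0$. So $-\operatorname{tr}_{\nu^\perp}D^2f\ge k+(J-2)\ell\ell'/r$. By (3) and (4),
$$\Box g\ge\tfrac k2|\nu+Dg|^2+kf+\ell\ell'\Big(\frac{J-2}r-k|\vartheta'|\Big)+(20-o(1))k\vartheta .$$
The bracket multiplying $\ell\ell'$ is positive, because $\vartheta'=o(1)$. ∎

### Roots

A *root* is a smooth hypersurface with $H=k$ that is a radial graph $|y|=\rho(z,y/|y|)$ over $\{r\le45\}\times S^k$ and satisfies
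$$\big||y|-1\big|\le\sigma/2,\qquad|\nu-(0,y)|\le2k^{-1/3},\qquad|A|\le4\sqrt k.$$
On $\{r\le44\}$ let $d$ be the signed distance to a root, positive on the side containing $y=0$. It is 1-Lipschitz, and
$$|d-(1-|y|)|\le\sigma/2.\tag{5}$$

In the layer $|d|\le k^{-2/3}$ we have $|d||A|=o(1)$. Nearest points are unique there: two of them, $p$ and $p'$, lie in a common graph of small slope, so $|p-p'|=|d||\nu(p)-\nu(p')|\le o(1)|p-p'|$. Hence $d$ is smooth in the layer, with $Dd=-(0,y)+o(1)$ and $|D^2d|\le5\sqrt k$.

**Lemma 2.** *Let $d$ be as above, or let $d=1-|y|$ on $\{r\le110\}$. Let $\vartheta$ be as in Lemma 1. At points where $|d|\le1.1\vartheta$:*

*(a) $g=d+\vartheta$ satisfies $\Box g\ge\frac k4|\nu+Dg|^2+k\vartheta$ for every $\nu$;*

*(b) $g=d-\vartheta$ satisfies $\Box g<0$ for $\nu=-Dg/|Dg|$.*

*Proof.* Let $\lambda_i$ be the principal curvatures at the nearest point. Then $-\operatorname{tr}D^2d=\sum\lambda_i/(1-d\lambda_i)$, which differs from $k$ by at most $(16+o(1))k|d|$.

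For $g=d\pm\vartheta$ we have $|Dg|^2=1+o(\vartheta)$, because the $z$-component of $Dd$ is $o(1)$. Since $D^2d(Dd,\cdot)=0$,
$$|D^2d(\nu,\nu)|\le5\sqrt k\,|\nu+Dd|^2\le10\sqrt k\,|\nu+Dg|^2+o(\vartheta).$$
Hence (3) and (4) give
$$\big|\Box g-\tfrac k2|\nu+Dg|^2\mp20k\vartheta\big|\le10\sqrt k\,|\nu+Dg|^2+18k\vartheta .$$
This proves (a). It also proves (b), since in that case $|\nu+Dg|=o(\vartheta)$. ∎

### A smooth maximum

Let $\beta=k/8$ and $\Psi(t)=e^{\beta t}\chi(t/\tau)$. Here $\chi$ is a fixed smooth nondecreasing function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-\frac12,\infty)$. For finitely many continuous functions $g_i$, define $F=\operatorname{smax}(g_i)$ by
$$\sum_i\Psi(g_i-F)=1.$$
Since $\Psi'\ge\beta\Psi$, this determines $F$ uniquely, and $\max g_i\le F\le\max g_i+\tau$. The operation is monotone and commutes with adding a constant. For a single function it returns that function.

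Call $i$ *active* at a point if $g_i\ge F-\tau$ there. If the active functions are smooth near the point, then so is $F$, and
$$DF=\sum\pi_iDg_i,\qquad \pi_i=\Psi'(g_i-F)\Big/\sum_j\Psi'(g_j-F).$$
The $\pi_i$ are probability weights supported on the active indices.

**Lemma 3.** *Suppose at most $k^2+1$ functions are active, each smooth with $|Dg_i|\le2$. Then $|D^2F|\le\max_{\rm active}|D^2g_i|+Ck$, and*
$$\Box F\ge\sum\pi_i\big(\Box g_i-\tfrac k8|\nu+Dg_i|^2\big)-1/k.$$

*Proof.* Differentiating the defining equation twice gives
$$D^2F=\sum\pi_iD^2g_i+\sum_i\frac{\Psi''(g_i-F)}{\sum_j\Psi'(g_j-F)}(Dg_i-DF)^{\otimes2}.$$
The denominator is at least $\beta$. Moreover $|\Psi''-\beta\Psi'|\le Ck^2e^{-k^{1/5}/16}$ everywhere. So the coefficients in the second sum may be replaced by $\beta\pi_i$, with a total error smaller than any power of $1/k$. Finally,
$$\sum\pi_i|\nabla g_i-\nabla F|^2\le\sum\pi_i|\nabla g_i|^2\le\sum\pi_i|\nu+Dg_i|^2.\qquad∎$$

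## 3. Placing the children

Let $\mathcal A=\{q\in\mathbb R^J:98\le|q|\le102\}$. Fix $\iota\in O(n+1)$ exchanging $\mathbb R^J$ with a $J$-dimensional subspace of $\mathbb R^{k+1}$. A *placement* is an isometry
$$T_jx=(q_j,0)+R_j\iota x,\qquad q_j\in\mathcal A,\quad R_j\in O(k+1).$$
Let $\Pi_j$ be the orthogonal projection onto $R_j\iota(\mathbb R^J)\subset\mathbb R^{k+1}$. A subscript $j$ denotes an object transported by $T_j$; for example, $d_j=d\circ T_j^{-1}$. On $\Omega$,
$$r_j=|\Pi_jy|<10,\qquad \xi_j=(z-q_j,\;y-\Pi_jy),\qquad|y_j|=|\xi_j|.$$

The next lemma says that the children can cover a cylinder of radius slightly less than $1$ while being sparse at radius slightly more than $1$. Their number is tuned to the actual root. Because of this, the margin is an absolute multiple of $\eta$, although the root is only known to within the much larger distance $\sigma$. This is what stops errors from growing from one generation to the next.

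**Lemma 4.** *For every root there are placements $T_1,\dots,T_N$ with the following properties on $\Omega$.*

*(a) $\|\Pi_i\Pi_j\|\le1/10$ for $i\ne j$.*

*(b) Let $\delta\in\{2\eta,\,2a_1\sigma\}$. At a point where $f\le-10\delta$, at most $k^2$ indices satisfy $d_j\ge-\delta$.*

*(c) If $r=100$ and $|y|\le1-100\eta$, then some $d_j>\eta$.*

*(d) If $r\ge100$ and $f\ge12\sqrt\alpha$, then some $d_j>\eta$.*

*Proof.* Choose the placements independently, with $q$ uniform in $\mathcal A$ and $R$ Haar distributed. For one placement and a unit vector $e\in\mathbb R^{k+1}$, put
$$B=|\Pi e|^2,\qquad\hat d(z',\rho)=d\big(\iota^{-1}R^{-1}(z',\rho e)\big),\qquad K=\{z':\hat d(z',1)\ge0\}.$$
Thus $d_j(z,\rho e)=\hat d(z-q,\rho)$ and $|y_j|^2=|z-q|^2+(1-B)\rho^2$. By (5),
$$\{|z'|^2\le B-2\sigma\}\subset K\subset\{|z'|^2\le B+2\sigma\}.\tag{6}$$
If $B\le\frac12$, $\rho\in[0.9,10]$ and $|\hat d|\le k^{-2/3}$, then
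$$\partial_\rho\hat d=-\rho(1-B)+o(1)\le-0.4.\tag{7}$$

Define
$$\mu=\mathbb E\big[|K|\,\mathbf 1_{B\le1/2}\big],\qquad N=\lceil|\mathcal A|/\mu\rceil.$$
These numbers do not depend on $e$. The variable $B$ has the Beta distribution with parameters $J/2$ and $(k+1-J)/2$. So $B\to\alpha$ in probability, and $\mathbb EB^J\le(3\alpha)^J$. Writing $\omega_J$ for the volume of the unit ball, we get from (6)
$$\tfrac12\omega_J(\alpha/4)^{J/2}\le\mu\le\omega_J(4\alpha)^{J/2},\qquad N\le(300/\sqrt\alpha)^J.\tag{8}$$
We show that each property holds with probability $1-o(1)$.

*(a)* For small $\alpha$, concentration of measure on the sphere gives $\mathbb P(|\Pi e|>1/20)\le e^{-ck}$. Use a $\frac12$-net, of size at most $5^J$, in the unit sphere of the range of $\Pi_j$. Then (a) fails with probability at most $N^25^Je^{-ck}$. By (8) this is $o(1)$ when $\alpha$ is small. In particular $N\,\mathbb P(B>\frac12)=o(1)$.

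For the other parts we use $1/k$-nets of the sets concerned. These have at most $e^{Ck\log k}$ points, and $1/k=o(\eta)$. A binomial variable with mean at most $3$ exceeds $k^2$ with probability at most $e^{-k^2}$. One with mean at least $k^2$ vanishes with probability at most $e^{-k^2}$. So it suffices to estimate the relevant means at a fixed point $(z,\rho e)$.

*(b)* Suppose that $f\le-10\delta$, $B\le\frac12$ and $\hat d(z-q,\rho)\ge-2\delta$.

If $r\le102+\sqrt\alpha$, then $\rho\ge1+8\delta$, and (7) gives $z-q\in K$.

If $r>102+\sqrt\alpha$, put $z_0=102z/r$. From (5) and $\rho^2\ge1-\ell^2$ we get $|z-q|^2\le B+\ell^2+o(1)$. On the other hand,
$$|z-q|^2\ge|z_0-q|^2+(r-102)^2\ge|z_0-q|^2+\ell^2+\alpha.$$
So $z_0-q\in K$ by (6).

In both cases the expected number of $j$ with $d_j\ge-2\delta$ is at most $N\mu/|\mathcal A|+o(1)\le3$.

*(c)* Let $r=100$ and $\rho\le1-100\eta$. Suppose that $B\le\frac12$ and $z-q\in(1+\eta)K$. Then $\hat d(z-q,1)\ge-\eta$. It follows that $\hat d(z-q,\rho)\ge2\eta$, by (7) if $\rho\ge0.9$ and by (5) otherwise. Since $z-(1+\eta)K\subset\mathcal A$, the expected number of such placements is at least $(1+\eta)^J\ge k^2$.

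*(d)* By (8), a ball of radius $4\sqrt\alpha$ inside $\mathcal A$ contains on average at least $2^J\ge k^2$ of the $q_j$. So, with probability $1-o(1)$, every point of $\mathcal A$ is within $9\sqrt\alpha$ of some $q_j$. At a point as in (d), there is then a $j$ with $|z-q_j|\le\ell+11\sqrt\alpha$. Hence
$$|y_j|\le\sqrt{1-2f}+11\sqrt\alpha\le1-\sqrt\alpha,$$
and (5) gives $d_j>\eta$. ∎

## 4. Trees and the supersolution

A *tree of depth $0$* is a copy of $\Omega$, called a *block*. A *tree of depth $L+1$* consists of a new top block $\Omega$, placements $T_j$ given by Lemma 4 for some root, and $N$ copies of a tree of depth $L$. The top block of the $j$-th copy is called a *child* of the new block. It is glued to the new block by $T_j$ along
$$\Omega\cap T_j\Omega=\{|y|<10,\ |y_j|<2\}.$$
On this overlap, $96<r<104$ and $r_j<10$.

The overlap of two different children is relatively compact in $\Omega$, because there $|y|\le|\Pi_i\Pi_jy|+4$, and so $|y|<5$. Blocks two generations apart do not meet. Hence a tree is a Hausdorff flat manifold with a locally isometric map to $\mathbb R^{n+1}$.

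The top block has generation $0$, and blocks of the last generation are called *leaves*. Each point lies in a unique block of least generation, its *home block*, and possibly in some children of that block. Below, the index $i$ runs over the blocks containing the point under consideration.

Define the *shell* $S$ by the conditions
$$\max_if_i\ge-\sigma,\qquad f_i\le12\sqrt\alpha\ \text{ for all } i,\qquad f_i\le\sigma\ \text{ whenever }r_i\le100.$$
Let $U=\{\operatorname{dist}(\cdot,S)<\sigma/10\}$. This set is relatively compact, and on it
$$\max_if_i\ge-2\sigma,\qquad f_i\le13\sqrt\alpha,\qquad f_i\le2\sigma\ \text{ whenever }r_i\le99.\tag{9}$$

### The function $w$

Fix a smooth nondecreasing function $a(r)$, equal to $a_1$ for $r\le22$ and to $a_2$ for $r\ge28$. On $U$ put
$$g_i=f_i+\sigma a(r_i)E(r_i),\qquad w=\operatorname{smax}(g_i),\qquad\mathcal E=\sum\pi_i|\nu+Dg_i|^2.$$
By (9), $8\sigma\le w\le14\sqrt\alpha$, and active blocks have $f_i\ge-O(\sigma)$. So a block is inactive near its own boundary, and $w$ is smooth. Also $|\nabla w|^2\le\mathcal E$.

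**Lemma 5.** *On $U$ we have $\Box w\ge kw+\frac k4\mathcal E$, except for an error $O(k\sigma)$ in the zones $22\le r_i\le28$.*

*Proof.* Suppose that a child $j$ of the home block is active. Then $w\le g_j+\tau\le(a_1+3)\sigma$. The home block has $g\ge f+30a_1\sigma$, so $f\le-20a_1\sigma$. Every active child has $g_j\ge0$, hence $f_j\ge-a_1\sigma$, and so $d_j\ge-2a_1\sigma$ by (5). By Lemma 4(b), at most $k^2+1$ blocks are active.

Now apply Lemmas 1 and 3, using $\sigma aE\ge10\sigma$ and $g_i\ge w-\tau$ for active $i$. In the zones $22\le r_i\le28$ there is only one block, and the derivatives of $a$ contribute $O(k\sigma)$ to (3). ∎

### A transverse vector field

**Lemma 6.** *There is a smooth vector field $Z$ on $U$ with $|Z|+|DZ|+|D^2Z|\le C$ such that*
$$Z\cdot\xi_i\ge1/30\qquad\text{whenever }f_i\ge-1/200.$$
*At points with $r\le90$ in their home block, $Z=\lambda(r)(0,y)$ with $\frac12\le\lambda\le1$.*

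*Proof.* Fix the following smooth functions, independently of $\alpha$ and $k$:

- $\tilde\ell\ge0$, with $(r-102)_+-\frac1{100}\le\tilde\ell\le(r-102)_+$;
- $\lambda$, monotone, equal to $\frac12$ for $r\le11$ and to $1$ for $r\ge20$;
- cutoffs $\chi_1,\chi_2,\chi_3$, decreasing from $1$ to $0$ across $[8,9]$, $[1.1,1.2]$ and $[\frac15,\frac14]$ respectively.

In the coordinates of the home block, put $\zeta=(\tilde\ell z/r,\,y)$ and $t_j=|\zeta-\Pi_j\zeta|/|\zeta|$, and define
$$Z=\lambda(r)\chi_1(|y|)\,\zeta+\tfrac12\sum_{\text{children }j}\chi_2(|y_j|)\chi_3(t_j)\,\xi_j .$$
For small $\alpha$, (9) gives $|\xi_i|\ge0.99$. Also $|\zeta-\xi|\le0.02$, so $|\zeta|\ge0.97$. Since $(z/r)\cdot(z-q_j)\ge r-102$, we have
$$\zeta\cdot\xi_j\ge t_j^2|\zeta|^2,\qquad t_j|\zeta|\le|\xi_j|.\tag{10}$$
If $t_j\le\frac14$ and $j'\ne j$, then $|\Pi_{j'}\zeta|\le0.35|\zeta|$ by Lemma 4(a), so $t_{j'}^2\ge0.87$. Thus locally at most one term of the sum is nonzero. The derivative bounds follow, with constants independent of the dimension.

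Where $|y|\ge9$, (9) gives a child with $|\xi_j|\le1.005$, and (10) shows that $Z=\xi_j/2$. This agrees with the child's own formula, so $Z$ is smooth across $|y|=10$.

It remains to prove transversality. Note that $f_i\ge-1/200$ implies $|\xi_i|\le1.005$.

Suppose first that $i$ is the home block, so that $\chi_1=1$. If no child term is present, then $Z\cdot\xi\ge\frac12\zeta\cdot\xi>0.4$. Otherwise $\lambda=1$, and $Z\cdot\xi\ge|\xi|(|\xi|-0.62)>0.3$.

Now suppose that $i=j$ is a child. If $t_j\le\frac15$, then $Z\cdot\xi_j\ge\frac12|\xi_j|^2$. If $t_j>\frac15$, then $|\zeta|<6$ by (10), so $\lambda\chi_1=1$. When no other child contributes, $Z\cdot\xi_j\ge|\zeta|^2/25>1/30$. When another child contributes, $Z\cdot\xi_j\ge0.87|\zeta|^2-0.6|\xi_j|>0.2$. ∎

Since $Dg_i=-\xi_i+o(1)$, Lemma 6 gives
$$Z\cdot Dw\le-1/31.\tag{11}$$

### The supersolution

Fix a smooth function $\gamma_0(r)$, equal to $0$ for $r\le20$ and to $1$ for $r\ge30$, with $\gamma_0'>0$ in between. On a block of generation $l$ put $\gamma=l+\gamma_0(r)$. These definitions agree on overlaps.

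For a solution of (2) in $U$, put $u=Z\cdot\nu$.

**Lemma 7.** *There are absolute constants $\Lambda$, $m$ and $p\in(0,1)$ such that, for small $\alpha$ and large $k$, the following hold along any solution of (2) in $U$.*

*(a) The function $v=u+\Lambda w$ satisfies $\Box v>0$ wherever $v=1/60$. Moreover, $v\ge1/60$ implies $u\ge1/100$.*

*(b) Let $b=k^{1/8}$. Wherever $u\ge1/100$, the function*
$$W=\big(u-\tfrac1{200}\big)^p\big(w^me^{-b\gamma}\big)^{1-p}$$
*satisfies $\Box W\ge(|A|^2+1)W$.*

*Proof.* In an orthonormal tangent frame $e_l$,
$$\Box u=|A|^2u+(\Box Z)\cdot\nu-2\sum_lD_{e_l}Z\cdot Ae_l\ge|A|^2u-C\sqrt k\,|A|-Ck.\tag{12}$$

*(a)* Suppose that $\frac1{100}\le u\le\frac1{60}$. Then (12) gives $\Box u\ge-Ck$. Every active block has $Z\cdot(\xi_i-\nu)\ge1/60$, so $\mathcal E\ge c$. Lemma 5 then gives $\Box w\ge ck$. Thus $\Box v>0$ for a large absolute $\Lambda$.

Now take $\alpha$ so small that $14\Lambda\sqrt\alpha\le1/150$. Then $v-\frac1{150}\le u\le v$, and (a) follows.

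*(b)* Put $G=u-\frac1{200}$, so that $\frac1{200}\le G\le C$. By (12), $\Box G\ge|A|^2G+|A|^2/400-Ck$. Hence, for an absolute $p\in(0,1)$,
$$\Box G/G\ge|A|^2/p-Ck.\tag{13}$$

Let $P=w^me^{-b\gamma}$, where $m\ge1$ is a constant. Then
$$\frac{\Box P}P=m\frac{\Box w}w+m\frac{|\nabla w|^2}{w^2}-b\,\Box\gamma-\Big|m\frac{\nabla w}w-b\nabla\gamma\Big|^2 .$$
Since $kw\ge8k\sigma\to\infty$, Lemma 5 gives
$$\frac{\Box P}P\ge mk+\frac{k\mathcal E}{8w}-b\,\Box\gamma-O(b^2)-O(k)\,\mathbf 1_{\{22\le r\le28\}}.$$

The derivatives of $\gamma$ vanish outside the zones $20\le r\le30$. In such a zone there is one block, $w=O(\sigma)$, and the $z$-component of $\nu$ satisfies $|\nu_z|\le\sqrt{\mathcal E}+O(\sigma)$. So (3) and Young's inequality give
$$-b\,\Box\gamma\ge\frac{bJ\gamma_0'}r-O(b)-O(bk)|\nu_z|\ge\frac{bJ\gamma_0'}r-\frac{k\mathcal E}{8w}-O(b^2k\sigma).$$
Here $b^2k\sigma=o(k)$. On $[22,28]$ the term $bJ\gamma_0'/r$ dominates the $O(k)$ error. Therefore $\Box P/P\ge(m-1)k$ everywhere.

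By concavity of the weighted geometric mean,
$$\Box W/W\ge p\,\Box G/G+(1-p)\,\Box P/P.$$
Together with (13), this proves (b) for a large absolute $m$. ∎

With $b'=(1-p)k^{1/8}$, we record that, where $u\ge1/100$,
$$k^{-C}e^{-b'\gamma}\le W\le Ce^{-b'\gamma}.\tag{14}$$

## 5. Adding one generation

**Proposition 8.** *For every $L\ge0$ there are a tree of depth $L$ and a smooth compact two-sided hypersurface $M_L$ with boundary, immersed in $U$, with the following properties.*

1. *$H=k$ and $v>1/60$.*
2. *$\operatorname{dist}(x,S)\le\frac\sigma{20}(1-2^{-\gamma(x)})$ for $x\in M_L$.*
3. *The part of $M_L$ in the region $r\le45$ of the top block is a root.*
4. *In each leaf, the part of $M_L$ with $r\ge40$ is a radial graph over $40\le r\le50$ satisfying $\big|1-|y|\big|\le\sigma a_2(E(r)-E(50))$. The sets $\{r=50,\ |y|=1\}$ in the leaves form $\partial M_L$.*

*Proof.* For $L=0$ take $\{r\le50,\ |y|=1\}$.

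Given $M_L$, apply Lemma 4 to its root and form the tree of depth $L+1$. Each of the $N$ subtrees carries a copy of $M_L$. From now on $\Omega$ denotes the new top block, and $j$ runs over its children. Outside $\Omega$, the objects $S$, $w$ and $Z$ are unchanged, and $\gamma$ has increased by $1$. Put
$$\mathcal T=\Omega\cup\bigcup_j\{r_j\le40\},\qquad\theta=\tfrac\sigma4E(r),\qquad\theta_j=\eta E(r_j).$$
Then $\theta\ge100\eta$ and $\eta E_*\le\theta_j\le\eta$. As before, at each point we use only the blocks containing it.

We first note that a point of $\mathcal T$ belongs to $S$ if
$$\max(f+\theta,\ d_j+\theta_j)\ge-\tau,\qquad d_j\le\eta\ \text{ for all }j,\qquad f\le\sigma\ \text{ if }r\le100.\tag{15}$$
Indeed, by (5), the first condition gives $\max_i f_i\ge-\sigma$ and the second gives $f_j\le\sigma$. The second condition and Lemma 4(d) also give $f<12\sqrt\alpha$ for $r\ge100$.

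**Step 1: the initial hypersurface.** On $\mathcal T$ let $F=\operatorname{smax}(f+\theta/2,\ d_j)$. On $\mathcal T\setminus\Omega$ we have $F=d_j$, so the set $\{F=0\}$ coincides there with the copies of $M_L$. Let $\Sigma_0$ consist of $\{F=0\}$ together with the parts of these copies outside $\mathcal T$.

On $\{F=0\}$ all arguments of smax are nonpositive, and the largest is at least $-\tau$. So (15) holds. In $\Omega$ we have $f\le-50\eta$, so at most $k^2+1$ arguments are active by Lemma 4(b).

Since $-DF=\sum\pi_i\xi_i+o(1)$, Lemma 6 shows that $\{F=0\}$ is smooth. It also shows that the normal $-DF/|DF|$ has $u\ge1/32$. Lemma 3 gives $|H|\le k^3$.

Thus $\Sigma_0$ is a smooth compact hypersurface in $U$ with $v>1/60$. It has $H=k$ outside $\Omega$.

**Step 2: the flow.** We solve (2) from $\Sigma_0$ with fixed boundary. Let $\phi_h$ be the local flow of $Z$ in $U$. Since $Z$ is transverse to $\Sigma_0$, the map $(x,h)\mapsto\phi_h(x)$, $x\in\Sigma_0$, is a local diffeomorphism. For graphs $h=h(x,t)$, the flow (2) is, up to reparametrization, a scalar quasilinear parabolic equation with $h=0$ on the boundary. All compatibility conditions hold, because $\Sigma_0$ is stationary near its boundary.

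We use the following standard fact [L, Chapters VIII and XII]. Such a problem has a smooth solution for a short time. As long as $(x,h,Dh)$ stays in a compact subset of the domain of the coefficients, the solution continues, and all its derivatives are bounded uniformly in time.

Let $\Sigma_t\subset U$, $0\le t<t_*$, be the maximal graphical solution. It has $u>0$. Steps 3–5 give estimates on this time interval. We use the normal parametrization when following points.

**Step 3: transversality.** In a leaf, put $d=1-|y|$ and $\vartheta=\sigma a_2E$. The part of $\Sigma_t$ with $r\ge40$ remains a radial graph, because $Z$ is radial there.

Let $0\le c'<\vartheta(50)$. The inequality $|d|<\vartheta-c'$ holds at $t=0$ and on $r=50$. It also holds on $r=40$, where $|d|\le3\sigma$ by (9).

At a first interior point of equality, either $d+\vartheta$ attains a minimum or $d-\vartheta$ attains a maximum. The first case contradicts Lemma 2(a). In the second case, with $g=d-\vartheta$, we have $\Box g\ge0$ and $\nu=\pm Dg/|Dg|$. The condition $u>0$ forces the minus sign, and this contradicts Lemma 2(b).

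So property 4 persists. In particular, $\nu=(0,y)+o(1)$ and $v>1/60$ on $\partial\Sigma_t$. Lemma 7(a) and the maximum principle now give $v>1/60$ on all of $\Sigma_t$. Hence $u\ge1/100$.

**Step 4: older generations barely move.** The speed $s$ solves $\Box s=|A|^2s$ and vanishes on the boundary. At $t=0$ it is bounded by $2k^3$ and supported where $\gamma\le1$. By Lemma 7(b), $e^{-t}W$ is a positive supersolution of the same equation. The maximum principle and (14) give
$$|s|\le k^Ce^{-t}e^{-b'(\gamma-1)}.\tag{16}$$
For large $k$, this implies $|s|\le k^{-2}e^{-t}4^{-\gamma}$ wherever $\gamma\ge2$.

Let $x\in\Sigma_t$ lie outside the interior of $\mathcal T$. Its distance from $\{\gamma<2\}$ is at least $10$. So its whole past trajectory lies in $\{\gamma\ge2\}$ and has length at most $2k^{-2}4^{-\gamma(x)}$. The trajectory starts at a point $x_0$ of a copy of $M_L$, with $\gamma(x_0)=\gamma(x)+o(1)$. Property 2 for $M_L$ gives
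$$\operatorname{dist}(x,S)\le\tfrac\sigma{20}\big(1-2^{1-\gamma(x_0)}\big)+2k^{-2}4^{-\gamma(x)}\le\tfrac\sigma{20}\big(1-2^{-\gamma(x)}\big).\tag{17}$$
We also obtain
$$|d_j|\le k^{-2}<\theta_j\qquad\text{on }\Sigma_t\cap\{r_j=40\}.\tag{18}$$

**Step 5: barriers.** We claim that the following hold on $\Sigma_t\cap\mathcal T$:

- (i) $F^+:=\operatorname{smax}(f+\theta,\ d_j+\theta_j)>0$;
- (ii) $d_j<\theta_j$ for every $j$;
- (iii) $1-|y|<\theta$ on $\Omega\cap\{r\le100\}$.

All three hold at $t=0$. By (18), (i) and (ii) cannot fail on $\{r_j=40\}$.

At a first zero of $F^+$ we have $\Box F^+\le0$, and the active arguments lie in $[-\tau,0]$. Active children therefore satisfy $|d_j|\le1.1\theta_j\le2\eta$. If the point lies in $\Omega$, then $f\le-100\eta$. By Lemma 4(b), at most $k^2+1$ arguments are active. Lemmas 1, 2(a) and 3 now give $\Box F^+\ge k\eta E_*-1/k>0$. This contradiction proves (i).

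At a first zero of $g=d_j-\theta_j$ we have $\Box g\ge0$ and $\nu=\pm Dg/|Dg|$. Since $u>0$ and $Z\cdot\xi_j\ge1/30$, the sign is minus. This contradicts Lemma 2(b), and proves (ii).

The same argument excludes a first zero of $1-|y|-\theta$ with $r<100$. At a zero with $r=100$ we would have $|y|\le1-100\eta$. Lemma 4(c) would then give some $d_j>\eta\ge\theta_j$, contradicting (ii). This proves (iii).

The three inequalities imply (15), so $\Sigma_t\cap\mathcal T\subset S$. In the region $r\le90$ of $\Omega$, where there is only one block, they also give
$$\big||y|-1\big|\le\sigma/4.\tag{19}$$

**Step 6: convergence.** By (17) and Step 5, $\Sigma_t$ satisfies property 2. So it stays in a fixed compact subset of $U$. Then (11) and the bounds on $w$ bound $h$, and $u\ge1/100$ bounds $Dh$. Hence $t_*=\infty$.

By (16), a subsequence of the $\Sigma_t$ converges smoothly to a hypersurface $M_{L+1}$ with $H=k$. It satisfies properties 2 and 4, the bound (19), and $v\ge1/60$. Equality $v=1/60$ is excluded in the interior by Lemma 7(a), and on the boundary by Step 3. So property 1 holds, and only property 3 remains.

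**Step 7: the new root.** We work on $M_{L+1}$ in the region $r\le90$ of $\Omega$, and write $y$ for $(0,y)$. Since $Z$ is radial there, this part of $M_{L+1}$ is a radial graph, with $y\cdot\nu\ge1/100$. By (19), $|f|\le\sigma$. Put
$$Q=\tfrac12|\nu-y|^2,\qquad Y=d\nu-dy,\qquad\epsilon=k^{-2/3}.$$
Then $1-y\cdot\nu=Q+f\le\min(0.99,\,Q+\sigma)$. In the Hilbert–Schmidt norm, $\big||A|-|Y|\big|\le\sqrt{k+1}$, so $|A|^2\le1.005|Y|^2+Ck$. Using $\Delta\nu=-|A|^2\nu$, $\Delta X=-k\nu$ and $|\nu_z|^2\le2Q$, we find
$$\Delta Q=|Y|^2-|A|^2(1-y\cdot\nu)+k(Q+f-|\nu_z|^2)\ge c|Y|^2-Ck(Q+\sigma),\tag{20}$$
$$-\Delta f\ge k(1-y\cdot\nu)\ge k(Q-\sigma).$$

*The normal.* Let $\kappa=k^{1/20}$, so that $\kappa\sigma=o(\epsilon)$. Put
$$Q_1=Q-\kappa f,\qquad Q_2=3\exp\big(\sqrt\kappa\,(r^2-90^2)\big).$$
Wherever $Q_1\ge\epsilon/2$, the two inequalities above give $\Delta Q_1\ge\frac12\kappa kQ_1$. Also $\Delta Q_2\le C\sqrt\kappa\,kQ_2$, and $Q_1\le Q_2$ on $r=90$.

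If the maximum of $Q_1-Q_2$ were at least $\epsilon/2$, it would be attained at an interior point with $\Delta(Q_1-Q_2)>0$. This is impossible. Therefore $Q\le\epsilon$ on $r\le89$, which gives $|\nu-y|\le2k^{-1/3}$.

*The curvature.* Let $\psi(r)\in[0,1]$ be a fixed cutoff, equal to $1$ for $r\le45$ and supported in $r<89$. Then $|\nabla\psi|\le C$ and $|\Delta\psi|\le Ck$. Consider a maximum point of $\psi|A|/(2\epsilon-Q)$. We claim that $\psi|A|\le2\sqrt k$ there.

We may assume that $|A|\ge2\sqrt k$ at this point. Then $|A|/3\le|Y|\le2|A|$. So (20) gives $\Delta Q\ge c|A|^2$, and $|\nabla Q|\le C\sqrt\epsilon\,|A|$. Simons' identity
$$\tfrac12\Delta|A|^2=|\nabla A|^2+k\operatorname{tr}A^3-|A|^4$$
implies $\Delta|A|\ge-k|A|^2-|A|^3$.

Write $\Phi=|A|/(2\epsilon-Q)$. At the maximum, $\nabla\log\Phi=-\nabla\log\psi$ and $\Delta\Phi/\Phi\le Ck/\psi^2$. Expanding the Laplacian of $|A|=(2\epsilon-Q)\Phi$, we obtain
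$$\frac{c|A|^2}\epsilon\le k|A|+|A|^2+\frac{Ck}{\psi^2}+\frac{C|A|}{\sqrt\epsilon\,\psi}.$$
The first two terms on the right are absorbed by the left side, since $\epsilon\to0$ and $|A|/\epsilon\ge k^{7/6}$. It follows that $\psi|A|\le C\sqrt{k\epsilon}$, which proves the claim.

Since $\epsilon\le2\epsilon-Q\le2\epsilon$, we conclude that $|A|\le4\sqrt k$ on $r\le45$. Together with (19), this proves property 3.

No requirement on $\alpha$ or $k$ depended on $L$, so the induction is complete. ∎

## 6. Proof of the Theorem

Fix $\alpha$ and $k$ as above. The local isometry from the tree to $\mathbb R^{n+1}$ makes each $M_L$ an immersed Euclidean hypersurface with $H=k$.

By Lemma 7(b), $W>0$ and $\Delta W+(|A|^2+1)W\le0$ on $M_L$. For $\varphi$ compactly supported in the interior of $M_L$, the ground-state identity gives
$$\int\big(|\nabla\varphi|^2-|A|^2\varphi^2\big)=\int W^2\Big|\nabla\frac\varphi W\Big|^2-\int\frac{\Delta W+|A|^2W}W\,\varphi^2\ge\int\varphi^2 .$$

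Choose $x_L\in M_L$ in the top block with $z=0$. We have $\gamma(x_L)=0$, $\gamma=L+1$ on $\partial M_L$, and $|D\gamma|\le C$. So the intrinsic distance from $x_L$ to $\partial M_L$ tends to infinity.

Let $x\in M_L$ be at intrinsic distance at least $1$ from the boundary. Since $u\ge1/100$ and $|DZ|\le C$, we have $Z(x)\cdot\nu\ge1/200$ on an intrinsic ball of fixed radius about $x$. So the sheet through $x$ contains a graph with uniformly bounded gradient over a disc of fixed radius in $Z(x)^\perp$. Interior estimates for the CMC equation [GT, Chapters 6 and 13] then bound $A$ and all its derivatives, independently of $x$ and $L$.

By pointed compactness for immersions with such bounds (see, for example, [M, Proposition 2.9]), a subsequence of $(M_L,x_L)$ converges smoothly to a complete, connected, two-sided immersed hypersurface $M^n\to\mathbb R^{n+1}$ without boundary. It has $H=k$ and bounded second fundamental form, and (1) passes to the limit. It is noncompact, since otherwise $\varphi\equiv1$ would violate (1).

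This proves the Theorem in dimension $n_0=J+k$. For $n>n_0$, take the product $M\times\mathbb R^{n-n_0}$. It has the same $H$ and $|A|$, and (1) follows by integrating over the Euclidean factor. ∎
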